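\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Discontinuous groups and Mumford uniformization in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Mumford curve is the quotient of an open subset of the projective line by a discontinuous subgroup of $\PGL_2(K)$, where $K$ is a non archimedean field. We determine what this construction can produce in higher dimension. If an open subset of $\PP^n$, $n\geq 2$, has a complete algebraic variety as its quotient by a discontinuous subgroup of $\PGL_{n+1}(K)$, then it is $\PP^n$, a torus, or Drinfeld's space over a local subfield of $K$. In the last case the group is an arithmetic lattice. More generally, for a linear action on an open subset of any normal projective variety, the group is, up to a finite and a central part, a cocompact lattice acting on a product of Drinfeld spaces and Schottky domains. No local field is assumed to be present, and the characteristic is arbitrary.\footnote{MSC2020: 14G22, 22E40, 20E42. Keywords: Rigid geometry, Discontinuous groups, Uniformization, Drinfeld spaces, Matroids.}
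\end{abstract}

\section*{\rm Introduction}

Fix an algebraically closed field $K$, complete for a non trivial non archimedean absolute value. If $\Gamma\subset\PGL_2(K)$ is finitely generated and discontinuous, with set of ordinary points $\Omega$, then $\Omega/\Gamma$ is an algebraic curve \cite{Mu1,G-P}. Such groups are plentiful. They exist for every $K$ and they move in families. In positive characteristic Voskuil and van der Put \cite{V-P} list those with a rational quotient and at most three branch points. They deduce the sharp bound, of order $g^{3/2}$, for the number of automorphisms of a Mumford curve of genus $g$.

For $\PP^n$ with $n\geq2$, two constructions are known. Suitable lattices in the torus $\mathbb{G}_m^n$ give abelian varieties. Further, let $F\subset K$ be a {\it local subfield}, i.e., one that is locally compact and not discrete. The {\it Drinfeld space} $\Omega^n_F$ is the complement in $\PP^n$ of the $F$-rational hyperplanes. Mustafin \cite{Mus} and Kurihara \cite{Ku} showed that its quotient by a cocompact lattice in $\PGL_{n+1}(F)$ is projective. Mumford's fake projective plane \cite{Mu2} arises in this way. Other domains have been tried: complements of more general families of hyperplanes in \cite{Mus}, and open subsets of other flag varieties in \cite{P-V,Vo}. These yield proper analytic spaces which are in general not algebraic.\\

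{\it We show that there are essentially no further algebraic examples.}\\

By a {\it uniformization} we mean a triple $(Y,\Omega,\Gamma)$ of the following kind. $Y$ is a normal irreducible projective variety spanning some $\PP^N$, the group $\Gamma\subset\PGL_{N+1}(K)$ preserves $Y$, and $\Omega$ is a non empty $\Gamma$-stable open subset of the analytic space $Y^{an}$ on which $\Gamma$ acts properly and cocompactly. Here {\it properly} means that a compact set meets its translate by $\gamma$ for only finitely many $\gamma\in\Gamma$. The uniformization is {\it algebraic} if $X=\Omega/\Gamma$ is an algebraic variety. For projective space the result is Theorem \ref{Pn}:\\

\noindent{\it Let $(\PP^n,\Omega,\Gamma)$ be an algebraic uniformization with $n\geq 2$. In suitable coordinates $\Omega$ is $\PP^n$, or $\mathbb{G}_m^n$, or $\Omega_F^n$ for a local subfield $F$. In the last case $\Gamma$ is a cocompact lattice in $\PGL_{n+1}(F)$.}\\

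These lattices are arithmetic \cite{Ma,Ve}. Thus the Schottky groups and the amalgams of dimension one have no counterpart for $n\geq 2$. If the residue field of $K$ has characteristic zero, only $\PP^n$ and the torus remain. The theorem is deduced from the general classification, Theorem \ref{main}:\\

\noindent{\it Let $(Y,\Omega,\Gamma)$ be any algebraic uniformization. After passing to a subgroup of finite index, there is an equivariant surjective morphism
\[\phi:\Omega\longrightarrow\Omega_1\times\cdots\times\Omega_s,\]
where each $\Omega_i$ is a Drinfeld space or the set of ordinary points of a Schottky group. The image of $\Gamma$ acts properly and cocompactly on the product, and the kernel contains a central subgroup $\mathbb{Z}^r$ of finite index. If $X$ is smooth and of general type, then $r=0$ and $\phi$ is proper.}\\

For example, no Zariski dense subgroup of a simple group of type other than $A$ uniformizes an algebraic variety, whatever $Y$ may be. In \S 7 we show that the growth $g^{3/2}$ is special to curves: for $\PP^n$ with $n\geq2$, in characteristic $p\nmid n+1$, the number of automorphisms is bounded linearly in $K_X^n$.\\

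The proof has four steps. In \S 1 we show that the complement of $\Omega$ is a union of algebraic subvarieties. This fails over $\mathbb{C}$, where the ball is a counterexample. In \S\S 2--3 the algebraicity of $X$ is used to reduce to the complement of a compact family of hyperplane sections. In \S 4 a rescaling argument produces a torus with an open orbit, and this leads to hyperplanes in a product of projective spaces. In \S 5 we reduce the hyperplanes at each point of the skeleton and obtain finite geometries. On average these have as many lines as points. By the theorem of de Bruijn and Erd\H{o}s they are projective planes, and the field $F$ appears as a field of coordinates. Earlier work and the origin of the methods are discussed in Remarks \ref{comp1} and \ref{comp2}.\\

Analytic spaces are those of Berkovich \cite{Be1}, and we often omit the superscript $an$. Algebraic groups are reduced. $\PP(W)$ is the space of lines in $W$. A set of $K$-points of an affine variety is {\it bounded} if all regular functions are bounded on it. The {\it support} of a point of $Y^{an}$ is its image in the scheme $Y$, and the point is {\it generic} if its support is the generic point. The generic points are dense.

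\section{\rm The limit set}

Let $(Y,\Omega,\Gamma)$ be a uniformization. We write $\cL=Y^{an}\setminus\Omega$ for the {\it limit set}, $G$ for the Zariski closure of $\Gamma$, and $\Sigma$ for a compact set with $\Gamma\Sigma=\Omega$. Enlarging $K$ and passing to a subgroup of finite index preserve the notions of uniformization and algebraicity. We assume that $G$ is connected. Algebraicity plays no role in this section.

\begin{proposition}\label{limit}
$\cL$ is a union of closed algebraic subvarieties of $Y$. For every irreducible closed subvariety $S$, the set $S\cap\Omega$ is connected. The group $\Gamma$ is finitely generated.
\end{proposition}

\begin{proof}
For a form $f$, compute $|f(x)|$ using homogeneous coordinates of $x$ with $\max|X_i|=1$. These functions define the topology of $Y^{an}$. Call $x,y$ {\it $(m,\epsilon)$-close} if for each $j\leq m$ there is a $c_j>0$ such that
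\[c_j|f(x)|\leq|f(y)|\leq e^{\epsilon}c_j|f(x)|\quad\mbox{for all forms $f$ of degree $j$.}\]
This relation is $\Gamma$-invariant. Taking $f=X_i^j$ gives $e^{-\epsilon}\leq c_j\leq1$. Since $\Sigma$ is compact, we can choose $m,\epsilon$ such that every point close to a point of $\Sigma$ lies in $\Omega$. By invariance, every point close to a point of $\Omega$ lies in $\Omega$.

Let $x\neq y$ be generic points of $S$. Over a large enough field $L$ they are the images of $L$-points $x',y'$ of a smooth connected projective curve $C\rightarrow S_L$. The arc from $x'$ to $y'$ in $C^{an}$ maps to a path of generic points of $S$. We claim that the path can be cut into finitely many pieces, each consisting of mutually close points.

The forms of degree $j$ over $K$, modulo those vanishing on $S$, are a finite dimensional space on which $x$ is a norm. It is equivalent to any other norm, since $K$ is complete. Hence the points of the arc near $x'$ all induce the same norm on this space. The same holds near $y'$. What remains of the arc has finite length for the canonical metric. If $f,g$ have degree $j$ and do not vanish on $S$, then the slopes of $\log|f/g|$ are bounded by the degree of $f/g$ on $C$ (see \cite{B-P-R}), hence by $j\deg\mathcal{O}_C(1)$. This proves the claim.

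So the generic points of $S$ lie either all in $\Omega$ or all in $\cL$. They form a dense path connected subset of $S$, which gives the first two statements. Finally, a group acting properly and cocompactly on a connected locally compact space is finitely generated.
\end{proof}

Whether a point lies in $\Omega$ thus depends only on its support. We may therefore say that a point of the scheme $Y$, or a point with values in any extension field, lies in $\Omega$. This property passes to generizations. In particular $\Omega$ contains all generic points, and an irreducible curve meeting $\Omega$ meets $\cL$ in a compact set of $K$-points.

\begin{lemma}\label{bounded}
{\rm (1)} If $x$ is generic and $B\subset G(K)$ is bounded, then $Bx$ is relatively compact in $\Omega$. Hence bounded subsets of $\Gamma$ are finite.\\
{\rm (2)} If $\Gamma$ acts properly on an open set $\Omega'\supset\Omega$, then $\Omega'=\Omega$.\\
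{\rm (3)} For a surjective homomorphism $G\rightarrow\bar G$ of algebraic groups, each bounded subset of $\bar G(K)$ is the image of a bounded set.
\end{lemma}

\begin{proof}
(1) On the forms of given degree, modulo the ideal of $Y$, the norms $bx$ with $b\in B$ are bounded below by one fixed norm. This passes to the closure of $Bx$, which therefore consists of generic points.

(2) $\Omega=\Gamma\Sigma$ is closed and dense in $\Omega'$.

(3) Over some non empty open set $\{f\neq0\}$ of $\bar G$ there is a finite surjective multisection. Finitely many translates of $f$ generate the unit ideal. So a bounded set is a finite union of sets, each bounded in a translate of $\{f\neq 0\}$. The preimage of a bounded set under a finite morphism is bounded.
\end{proof}

Let $E$ be an effective Weil divisor on $Y$. A connected linear group acting on $Y$ fixes the class of $E$ and acts on $|E|=\PP(H^0(Y,\mathcal{O}(E)))$ by projective transformations (see \cite{Br}). Let $\PP(W_E)\subset|E|$ be the span of the orbit $GE$. Since this orbit is irreducible, a transformation fixing each of its points is the identity on $\PP(W_E)$.

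\begin{lemma}\label{divisors}
Suppose that the support of $E$ lies in $\cL$.\\
{\rm (1)} The members of $|E|$ with support in $\cL$ form a compact subset of $|E|(K)$.\\
{\rm (2)} A connected algebraic subgroup of $\PGL_{N+1}$ which preserves $Y$ and commutes with $\Gamma$ fixes $E$, and acts trivially on $\PP(W_E)$.
\end{lemma}

\begin{proof}
(1) These members correspond to the functions $f\in H^0(Y,\mathcal{O}(E))$ without zeros on $\Omega$. Such a function has constant absolute value on every disc mapping to $\Omega$. Hence a non zero limit of such functions has no zeros either, and the set is closed. Choose a smooth connected projective curve $C\rightarrow Y$ through so many points of $\Omega(K)$ that restriction to $C$ is injective on $H^0(Y,\mathcal{O}(E))$. This embeds $|E|$ in a symmetric power of $C$. The image of our set consists of divisors supported on the compact set $C\cap\cL\subset C(K)$.

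(2) If an element $z$ of the group is near $1$, then $z^{-1}\Sigma\subset\Omega$. So $z^{-1}\Omega\subset\Omega$ and $z\cL\subset\cL$. By (1), the map $z\mapsto zE$ sends a neighbourhood of $1$ into a compact set of $K$-points. As $K$ is not locally compact, this map is constant. The group commutes with $G$, and so fixes every point of $GE$.
\end{proof}

Let $\cH\subset\PP(W)(K)$ be compact and span $W$. We use the same letter for a point of $\cH$ and a vector representing it. Let $\Omega(\cH)\subset\PP(W^*)$ be the complement of the hyperplanes $\{h=0\}$, $h\in\cH$. Fix a maximum norm on $W$ and normalize the coordinates of points as before, so that $|w(x)|\leq\|w\|$.

\begin{lemma}\label{proper}
$\Omega(\cH)$ is open. For a compact $\Sigma'\subset\Omega(\cH)$ there is a $c>0$ with $|h(x)|\geq c\|h\|$ for all $h\in\cH$, $x\in\Sigma'$. The elements $g\in\PGL(W)$ with $g\cH=\cH$ and $g\Sigma'\cap\Sigma'\neq\emptyset$ form a bounded set.
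\end{lemma}

\begin{proof}
The first two statements follow from the compactness of $\cH$. By the second, $g$ has a representative such that $\|gh\|/\|h\|$ lies between two positive constants, independent of $g$ and $h\in\cH$. Since $\cH$ spans $W$ and is $g$-stable, this bounds $g$ and $g^{-1}$.
\end{proof}

\section{\rm A continuity principle}

In \S\S 2--3 the uniformization is algebraic, with quotient map $\pi:\Omega\rightarrow X$. The variety $X$ is complete. The next result says that a family of curves in $\Omega$ cannot acquire isolated limit points under specialization.

\begin{proposition}\label{cont}
Let $\cT$ be an irreducible variety, $U\subset\mathbb{A}^1$ Zariski open, and $h:\cT\times U\dashrightarrow Y$ a rational map. Let $\mathcal{Z}\subset\cT\times U\times Y$ be the closure of its graph and $\tau$ a point of the scheme $\cT$. Suppose that\\
{\rm (i)} $h$ maps all points of the generic fibre $U_{K(\cT)}$ into $\Omega$, and\\
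{\rm (ii)} $h$ is defined at the generic point of $\tau\times U$ and maps it into $\Omega$.\\
Then the fibre of $\mathcal{Z}$ over $\tau$ is mapped into $\Omega$.
\end{proposition}

\begin{proof}
Take a point $z$ of that fibre. Over a large enough field, $z$ and the generic point of $\mathcal{Z}$ define two rational points, and we join them by an irreducible curve. We replace $K$ by this field and $\cT$ by the normalization of the curve. Now $\cT$ is a smooth curve, $\tau\in\cT(K)$, and we have a morphism $\sigma:\cT\rightarrow U$. We must show that the map $y(t)=h(t,\sigma(t))$, extended to all of $\cT$, has $y(\tau)\in\Omega$.

Take analytic coordinates $t,w$ near $(\tau,\sigma(\tau))$ such that $\tau$ is $t=0$ and the graph of $\sigma$ is $w=0$. Let $\eta_s$ be the Gauss point of $\{|t|\leq s\}$. The map $\Phi=\pi\circ h$ is defined on an open set. By (i) this set contains the whole fibre over each $\eta_s$. By (ii) it contains a small disc over $t=0$, apart from a compact set of $K$-points. On that compact set $|w|$ takes only countably many values. So $\Phi$ is defined on some closed annulus over $t=0$.

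Let $X_0\subset X$ be an affine open set meeting the image of this annulus. All but finitely many points of the annulus map to $X_0$. Hence there are small $r,\rho\in|K^*|$ such that $\Phi$ maps $\{|t|\leq r,\ |w|=\rho\}$ to $X_0$. Let $A$ be the ring of analytic functions on $\{|t|\leq r\}$, and $R$ that on $\{|t|\leq r,\ |w|\leq\rho\}$. Finitely many generators of $\mathcal{O}(X_0)$ pull back to Laurent series $f_i=\sum_{j\in\mathbb{Z}}a_{ij}w^j$ with $a_{ij}\in A$.

Over $\eta_r$ the $f_i$ are meromorphic on the whole disc $|w|\leq\rho$. So there is a polynomial $Q(w)\neq0$, with coefficients in the completed residue field of $\eta_r$, such that no $Qf_i$ contains negative powers of $w$. This is a system of linear equations over $A$ for the finitely many coefficients of $Q$. Since $A$ embeds in that field, there is a non zero solution $Q\in A[w]$. Thus all $f_i$ lie in the field of fractions of $R$, and $\Phi$ defines a point of $X$ over this field.

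As $X$ is complete, this point extends over the generic point of $w=0$, and its restriction to $w=0$ extends to some $\psi\in X(A)$. The identity theorem on the disc over $\eta_s$ gives $\pi(y(\eta_s))=\psi(\eta_s)$ for $0<s\leq r$. So the path $\pi(y(\eta_s))$ converges in $X$ as $s\rightarrow0$. Its limit has a neighbourhood whose preimage is a disjoint union of open, relatively compact subsets of $\Omega$. The path $y(\eta_s)$ eventually stays in one of these. Therefore its limit $y(\tau)$ lies in $\Omega$.
\end{proof}

\begin{lemma}\label{stable}
A connected algebraic subgroup $H\subset\PGL_{N+1}$ which preserves $Y$ and each prime divisor in $\cL$ preserves $\Omega$. This remains true over extensions of $K$.
\end{lemma}

\begin{proof}
Enlarging $K$ adds no prime divisors to $\cL$, so it suffices to treat $K$-points. The variety $H$ is rational. Hence $H$ is generated by the images of morphisms $u:U\rightarrow H$ with $U\subset\mathbb{A}^1$ open and $1\in u(U)$. We apply Proposition \ref{cont} with $\cT=Y$ and $h(y,w)=u(w)y$.

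The fibres of $h$ have dimension one. So a point of the generic fibre maps to the generic point of $Y$ or of a prime divisor $E$. If $E\subset\cL$, then $h^{-1}(E)=E\times U$, and this does not meet the generic fibre. Thus (i) holds. For $\tau\in\Omega$ the generic point of $\tau\times U$ maps to a generization of $\tau$, which gives (ii).
\end{proof}

\begin{lemma}\label{unipotent}
Let $H$ be as in Lemma {\rm\ref{stable}}. Suppose that $H$ is a normal subgroup of $G$, generated by connected unipotent groups. Then $H(K)\Sigma'$ is relatively compact in $\Omega$ for each compact $\Sigma'\subset\Omega$.
\end{lemma}

\begin{proof}
$H$ is a product of finitely many connected unipotent subgroups. So there is a surjective morphism $u:\mathbb{A}^k\rightarrow H$ with $u(0)=1$, given by an invertible matrix of polynomials of degree $\leq\delta$. For $g\in G$, $a\in\mathbb{A}^k$, $y\in Y$, the curve $w\mapsto g\,u(aw)\,y$ is a point of $\PP(K[w]_{\leq\delta}^{N+1})$. Let $\cT$ be the Zariski closure of the set of these points, and let $h:\cT\times\mathbb{A}^1\dashrightarrow Y$ be evaluation. Since $H$ is normal, the generic curve lies in the $H$-orbit of the generic point of $Y$. So (i) of Proposition \ref{cont} holds.

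Suppose that $u(a_\nu)x_\nu$ leaves every compact subset of $\Omega$, where $x_\nu\in\Sigma'$. Put $c_\nu(w)=u(a_\nu w)x_\nu$. Let $\zeta$ be the Gauss point of $\{|w|\leq 1\}$, and choose $\gamma_\nu\in\Gamma$ with $\gamma_\nu c_\nu(\zeta)\in\Sigma$. By properness, the sequence $\gamma_\nu c_\nu(w_0)$ fails to be relatively compact in $\Omega$ for $w_0=0$ or for $w_0=1$. Then the points $(\gamma_\nu c_\nu,w_0,\gamma_\nu c_\nu(w_0))$ of $\mathcal{Z}^{an}$ accumulate at some $(\tau,w_0,y)$ with $y\in\cL$. Evaluation at $\zeta$ is defined and continuous on all of $\cT^{an}$, so $\tau(\zeta)\in\Sigma$. Thus the support of $\tau$ satisfies (ii). Proposition \ref{cont} gives $y\in\Omega$, a contradiction.
\end{proof}

\section{\rm Reduction to hyperplane sections}

For an effective divisor $E\subset\cL$, let $G_E$ be the identity component of the kernel of $G\rightarrow\PGL(W_E)$. A connected group fixing a divisor fixes its components, and so $G_{E+E'}\subset G_E\cap G_{E'}$. Choose $E$, possibly zero, such that $G_1:=G_E$ is minimal. Then $G_1$ fixes every prime divisor in $\cL$. By Lemma \ref{divisors} it contains the connected centre of $G$. Let $G_2\subset G_1$ be the subgroup generated by the connected unipotent subgroups. Then $G_1/G_2$ is a torus, and it is central in $G/G_2$ because $G$ is connected.

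Write $W=W_E$, and let $\bar G,\bar\Gamma$ be the images of $G,\Gamma$ in $\PGL(W)$. The closure $\cH\subset\PP(W)(K)$ of $\Gamma E$ spans $W$. By Lemma \ref{divisors} it is compact and its members lie in $\cL$. Let $\phi:Y\dashrightarrow\PP(W^*)$ be the map defined by $W$, let $Z$ be the closure of its image, and put $Z^\circ=Z\cap\Omega(\cH)$. Then $\phi$ is regular on $\Omega$ and maps $\Omega$ to $Z^\circ$.

\begin{proposition}\label{reduction}
The group $\bar\Gamma$ acts properly and cocompactly on $Z^\circ$, and $\phi(\Omega)=Z^\circ$. The kernel of $\Gamma\rightarrow\bar\Gamma$ contains, with finite index, a central subgroup $\mathbb{Z}^r$ of $\Gamma$.
\end{proposition}

\begin{proof}
Let $\gamma_1,\dots,\gamma_k$ generate $\Gamma$. Let $\gamma$ run over the elements of $\Gamma$ whose image lies in a given bounded subset of $\bar G$. By Lemma \ref{bounded}(3), $\gamma=gb$ with $g\in G_1(K)$ and $b$ in a fixed bounded set. Then
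\[\gamma^{-1}\gamma_i\gamma\in G_2(K)\cdot b^{-1}\gamma_ib .\]
Fix a generic point $x$. By Lemmas \ref{bounded}(1) and \ref{unipotent}, the points $\gamma^{-1}\gamma_i\gamma x$ stay in a compact subset of $\Omega$. So there are finitely many possibilities for each $\gamma^{-1}\gamma_i\gamma$. Hence the $\gamma$ lie in finitely many cosets of the centre of $\Gamma$. This centre has finite image in $\bar G$. Therefore bounded subsets of $\bar\Gamma$ are finite, and a subgroup of finite index of the kernel is central.

By Lemma \ref{proper}, $\bar\Gamma$ acts properly on $Z^\circ$. So $\phi(\Omega)=\bar\Gamma\phi(\Sigma)$ is closed in $Z^\circ$. It contains the generic points, hence it equals $Z^\circ$. Finally, the kernel acts properly and cocompactly on the fibre of $\Omega\rightarrow Z^\circ$ over a $K$-point. By Proposition \ref{limit} this fibre has finitely many connected components. So the kernel is finitely generated.
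\end{proof}

\section{\rm A torus with an open orbit}

We now study the action on $Z^\circ$ and write $G,\Gamma$ for $\bar G,\bar\Gamma$. Algebraicity is not used in \S\S 4--5. Let $d=\dim Z$, and let $\Sigma$ be compact with $\Gamma\Sigma=Z^\circ$. The results of \S 1 apply to the normalization $\tilde Z$ of $Z$. By Lemma \ref{divisors}(2) the centre of $G$ is finite.

\begin{theorem}\label{product}
There are vector spaces $W_1,\dots,W_s$ of dimension $\geq 2$, a bijective homomorphism $G\rightarrow\prod\PGL(W_i)$, and an equivariant birational map $Z\dashrightarrow\prod\PP(W_i^*)$ which identifies $Z^\circ$ with $\prod\Omega(\cH_i)$, for compact spanning sets $\cH_i\subset\PP(W_i)(K)$.
\end{theorem}

The case $d=0$ is trivial, so assume $d>0$. Call $x\in Z^{an}$ {\it monomial} if there are $h_0,\dots,h_d\in\cH$, not vanishing at $x$, such that the ratios $u_i=h_i/h_0$ satisfy $|\sum c_\alpha u^\alpha|=\max|c_\alpha u^\alpha|$ at $x$ for all polynomials. Monomial points are generic, and they form a $\Gamma$-stable set.

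\begin{lemma}\label{monomial}
There is a $c>0$ such that $|w(x)|\geq c\|w\|$ for all $w\in W$ and all monomial $x\in\Sigma$.
\end{lemma}

\begin{proof}
The defining condition persists if $h_i$ is replaced by $h_i'$ with $|h_i-h_i'|<|h_i|$ at $x$. By Lemma \ref{proper} and the compactness of $\cH$, finitely many tuples $(h_0,\dots,h_d)$ serve for all $x\in\Sigma$. Fix one tuple. Let $\Theta^\delta+a_1(w)\Theta^{\delta-1}+\cdots+a_\delta(w)$ be the characteristic polynomial of $w/h_0$ for the finite extension $K(Z)/K(u)$. Each $a_j$ is a homogeneous polynomial map from $W$ to a finite dimensional subspace of $K(u)$.

The points $x$ restrict to Gauss norms on $K(u)$ whose radii lie in a compact set. These are uniformly equivalent on that subspace. So the $|a_j(w)|$ are bounded above for $\|w\|=1$. Since $a_\delta(w)\neq0$ for $w\neq0$, the Nullstellensatz shows that $|a_\delta(w)|$ is also bounded below. Hence the roots of the polynomial are bounded away from zero.
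\end{proof}

\begin{lemma}\label{torus}
$G$ contains a torus $T$ of dimension $d$ with an open orbit $O\subset Z$ such that $Z^\circ\subset O$. Moreover $T(K)\subset\Gamma B$ for a bounded set $B$.
\end{lemma}

\begin{proof}
Choose $h_0,\dots,h_d\in\cH$ with algebraically independent ratios $u_i$. By de Jong's theorem \cite{dJ} there is a generically finite surjection $Z'\rightarrow Z$, with $Z'$ smooth and projective, such that the zeros and poles of the $u_i$ lie in a divisor with strict normal crossings. Take a real valuation of $K(Z')$, trivial on $K$, for which the values of the $u_i$ are independent over $\mathbb{Q}$. Its centre must lie on $d$ components of the divisor. So it is a closed point with local coordinates $t_1,\dots,t_d$ such that $u_i=\mbox{unit}\cdot t^{n_i}$, and the exponents $n_i\in\mathbb{Z}^d$ are independent.

After clearing denominators, $W$ becomes a space of convergent power series in $t$. Fix $a\in\mathbb{R}_{>0}^d$ with $\mathbb{Q}$-independent coordinates, and order the exponents $m$ by $\langle m,a\rangle$. Choose a basis $w_j$ of $W$ with distinct initial terms $t^{m_j}$. We may take the norm on $W$ for which this basis is orthonormal. Let $A=\mathbb{G}_m^d$ act on $W$ by $s\cdot w_j=s^{m_j}w_j$.

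Choose $s_\nu\in A(K)$ with $-\log|s_\nu|=\nu a+O(1)$. Let $x_\nu\in Z^{an}$ be the image of the Gauss point with $|t|=|s_\nu|$. For large $\nu$ the initial term of each $w_j$ strictly dominates there. Hence $x_\nu$ is monomial, and $|w(x_\nu)|=\|s_\nu w\|$ up to a factor independent of $w$. Choose $\gamma_\nu\in\Gamma$ with $\gamma_\nu^{-1}x_\nu\in\Sigma$. By Lemma \ref{monomial}, the elements $k_\nu=s_\nu\gamma_\nu$ are bounded in $\PGL(W)$.

By Chevalley's theorem $G$ is the stabilizer of a point $o$ in a projective representation of $\PGL(W)$. The sequence $k_\nu o=s_\nu o$ converges to an $A$-fixed point $o'$. Likewise $s_\nu h_i$ converges in $\PP(W)$ to the basis vector $v_i$ having the same initial exponent as $h_i$. After passing to a subsequence, $\gamma_\nu^{-1}h_i$ converges to some $h_i'\in\cH$. Since the $k_\nu$ are bounded, $k_\nu h_i'\rightarrow v_i$. An accumulation point $k$ of the $k_\nu$ in $\PGL(W)^{an}$ therefore satisfies
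\[ko=o',\qquad kh_i'=v_i\quad(i=0,\dots,d).\]
These are algebraic equations over $K$, so they also have a solution $k\in\PGL(W)(K)$.

Let $T$ be the image of $k^{-1}Ak$ in $\PGL(W)$. It fixes $o$, so $T\subset G$. The $h_i'$ are eigenvectors of $T$, and their ratios transform by the independent characters $n_i$. Hence all $T$-orbits in $O=Z\cap\{h_0'\cdots h_d'\neq0\}$ have dimension $d$. Thus $O$ is a single orbit, and it contains $Z^\circ$.

Finally let $x$ be monomial for $(h_0',\dots,h_d')$. Then $tx$ is monomial for all $t\in T(K)$. Choose $\gamma$ with $\gamma^{-1}tx\in\Sigma$. By Lemma \ref{monomial}, $\gamma^{-1}t$ lies in a fixed bounded set.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{product}}]
Since $O$ spans $\PP(W^*)$, the action of $T$ on $O$ is free. So $\tilde Z$ is a projective toric variety. Its $T$-stable prime divisors $E_\rho$ lie in the limit set. Let $x_\rho$ be the corresponding homogeneous coordinates \cite{Co}. The sections of each divisor class have a basis of monomials in the $x_\rho$.

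The span $W_\rho$ of the $G$-orbit of $x_\rho$ is $T$-stable, hence spanned by monomials. Each $g\in G(K)$ acts by a substitution $x_\rho\mapsto f_\rho\in W_\rho$. Indeed, choose $f_\rho$ with divisor $g^{-1}E_\rho$. A comparison of divisors shows that the substitution agrees with $g^*$ on the characters of $T$ up to constants, and these can be absorbed in the $f_\rho$.

Write $\rho\succeq\rho'$ if $x_{\rho'}$ divides a monomial in $W_\rho$, and take the transitive closure of this relation. Give $x_\rho$ the degree of $E_\rho$ with respect to an ample class. The monomials in $W_\rho$ all have the degree of $x_\rho$. So the variables in one equivalence class $I$ have equal degrees. For $\rho\in I$, a monomial in $W_\rho$ therefore either is a variable from $I$ or contains no variable from $I$.

Let $I$ be a maximal class, so that its variables do not occur in $W_\rho$ for $\rho\notin I$. Let $\lambda_I(c)\in T$ multiply the variables from $I$ by $c$ and fix the others. Conjugation by $\lambda_I(c)$, in the appropriate direction, leaves $f_\rho$ unchanged for $\rho\notin I$. For $\rho\in I$ it changes $f_\rho=\ell+f'$ into $\ell+c^{-1}f'$, where $\ell$ is the part that is linear in the variables from $I$. So, with $\lambda=\lambda_I^{\pm1}$, the set $\{\lambda(c)^{-1}g\lambda(c):|c|\geq1\}$ is bounded for each $g\in G(K)$.

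Write $\lambda(c)=\gamma_cb_c$ with $\gamma_c\in\Gamma$ and $b_c\in B$. For a generator $\gamma$ of $\Gamma$, the elements $\gamma_c^{-1}\gamma\gamma_c$ with $|c|\geq1$ form a bounded, hence finite, set. As the centre of $\Gamma$ is finite, there are finitely many $\gamma_c$. So $\lambda(c)$ is bounded for $|c|\geq1$, which means that $\lambda_I$ is trivial.

For $\rho\in I$, the monomials in $W_\rho$ now all have the $\lambda_I$-weight of $x_\rho$. So they are variables from $I$. Thus no class lies strictly below a maximal class, and all classes are maximal. For $\rho\in I$ the space $W_\rho$ is the span $W_I$ of the variables from $I$, and $G$ acts irreducibly on it. Since all $\lambda_I$ are trivial, the ratios of variables from the same class generate the character group of $T$. So $\tilde Z\dashrightarrow\prod\PP(W_I^*)$ is an open immersion on $O$.

The homomorphism $G\rightarrow\prod\PGL(W_I)$ is then injective. Its image is reductive, by irreducibility, and has maximal rank. In type $A$ such a subgroup is a Levi subgroup, and by irreducibility it is the whole group. Let $\cH_I$ be the closure of the $\Gamma$-orbits of the variables from $I$. By Lemma \ref{divisors} it is compact and $Z^\circ\subset\prod\Omega(\cH_I)$. By Lemma \ref{proper} the action on this product is proper. Lemma \ref{bounded}(2) gives equality.
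\end{proof}

\section{\rm The realizable families of hyperplanes}

\begin{theorem}\label{field}
Let $\cH_i\subset\PP(W_i)(K)$ be compact spanning sets. Suppose that a Zariski dense subgroup $\Gamma\subset\prod\PGL(W_i)$ preserves them and acts properly and cocompactly on $\prod\Omega(\cH_i)$. Put $n_i=\dim W_i-1\geq 1$, and let $\cG_i\subset\PGL(W_i)(K)$ be the stabilizer of $\cH_i$. Then for each $i$ one of the following holds.\\
{\rm (a)} In suitable coordinates $\cH_i=\PP^{n_i}(F_i)$ and $\cG_i=\PGL_{n_i+1}(F_i)$, for a local subfield $F_i\subset K$.\\
{\rm (b)} $n_i=1$, and $\cG_i$ contains with finite index a Schottky group whose set of ordinary points is $\Omega(\cH_i)$.
\end{theorem}

We treat one factor and omit its index. We may enlarge $K$ such that $|K^*|=\mathbb{R}_{>0}$, since the coordinates in (a) will be defined by points of $\cH$.

\subsection{\rm The skeleton}

Let $\cS$ be the set of norms on $W$, up to a scalar, which have an orthogonal basis in $\cH$. The norms with a given orthogonal basis $h_0,\dots,h_n$ form an {\it apartment}. The coordinates $-\log\|h_j\|$ identify it with $\mathbb{R}^{n+1}/\mathbb{R}(1,\dots,1)$. Volumes of rational polyhedra are normalized by the lattice $\mathbb{Z}^{n+1}/\mathbb{Z}(1,\dots,1)$.

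For $\xi\in\cS$, reduction modulo the open unit ball maps $\cH$ onto a finite spanning subset $M_\xi$ of projective $n$-space over the residue field. We regard $M_\xi$ as a matroid, and call its flats of rank $1,2,3$ points, lines and planes. A flat $A$ defines a direction $e_A$ at $\xi$, as follows. Take an orthonormal basis in $\cH$ whose reduction contains a basis of $A$, and increase the coordinates belonging to $A$ at unit speed.

On a bounded set of norms, elements of $\cH$ that are near enough to each other have the same reduction. There we may replace $\cH$ by a finite subset, and $\cS$ becomes a tropical linear space. We use the following standard description (\cite{Sp}, \S 2; \cite{F-S}, \S 2; \cite{J-S-Y}).

\begin{itemize}
\item[(S1)] $\cS$ is a locally finite polyhedral complex of dimension $n$, with each cell in an apartment. On the interior of a cell $M_\xi$ is constant. The tangent space of the cell is spanned by the $e_A$, where $A$ runs over the connected components of $M_\xi$. In codimension $c$ there are $n+1-c$ components.
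\item[(S2)] A small move in the direction $e_A$ replaces $M_\xi$ by the direct sum of the restriction $M_\xi|A$ and the contraction $M_\xi/A$.
\item[(S3)] The cells having a given cell as a facet are reached, once each, by the directions $e_A$, where $A$ is a proper non empty flat of a component $M'$ such that $M'|A$ and $M'/A$ are connected.
\end{itemize}

\begin{lemma}\label{skeleton}
$\Gamma$ acts properly and cocompactly on $\prod\cS_i$.
\end{lemma}

\begin{proof}
The action is proper because bounded subsets of $\Gamma$ are finite. A point $(\xi_i)$ determines a Gauss point of $\prod\Omega(\cH_i)$, which we may move into a fixed compact set. By Lemma \ref{proper}, an orthogonal basis of $\xi_i$ in $\cH_i$ may then be replaced by a nearby one from a fixed finite set, and the norms of its vectors are bounded above and below. So $\xi_i$ lies in a compact part of one of finitely many apartments.
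\end{proof}

\subsection{\rm Counting points and lines}

In this subsection $n\geq2$. We recall the theorem of de Bruijn and Erd\H{o}s \cite{B-E}: {\it a finite plane with $v$ points and $b$ lines has $b\geq v$, and if $b=v$ then any two of its lines have a common point}.

\begin{lemma}\label{planes}
Let $\xi$ lie in the interior of a cell of codimension two, and let the plane $\Pi$ be a component of $M_\xi$. Then any two lines of $\Pi$ meet in a point of $\Pi$.
\end{lemma}

\begin{proof}
For a cell $P$ of codimension one, the components of the matroid are points and one line $A$, which has $k_P\geq3$ points. The vector $u_P=e_A$ is tangent to $P$. For a Lipschitz function $\chi$ on $\cS$ with compact support, the divergence theorem gives
\[\int_P\partial_{u_P}\chi=-\sum_Q\ell_{P,Q}(u_P)\int_Q\chi .\]
Here $Q$ runs over the facets of $P$, and $\ell_{P,Q}$ is the primitive integral linear form which vanishes along $Q$ and is positive towards $P$. We multiply by $k_P-2$, sum over $P$, and compute $\sum_P(k_P-2)\ell_{P,Q}(u_P)$ for a fixed $Q$. Apart from points, the components for $Q$ are two lines or one plane.

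Suppose they are two lines. Passing to an adjacent $P$ splits one of them, and $u_P$ belongs to the other. So $u_P$ is tangent to $Q$ and the sum is zero.

Suppose they are one plane $\Pi$, with $v_Q$ points and $b_Q$ lines. A line $A$ with $k_A\geq3$ points gives a cell with $k_P=k_A$ and $u_P=e_A$, so that $\ell_{P,Q}(u_P)=1$. A point $x$ lying on $r_x\geq3$ lines gives a cell with $k_P=r_x$ and $u_P=e_\Pi-e_x$, so that $\ell_{P,Q}(u_P)=-1$. Both $\sum k_A$ and $\sum r_x$ count the incidences in $\Pi$. So the sum equals
\[\sum_A(k_A-2)-\sum_x(r_x-2)=2(v_Q-b_Q).\]

Define measures $\mu=\sum(k_P-2){\rm vol}_P$ and $\mu'=\sum(b_Q-v_Q){\rm vol}_Q$, the last sum being over the cells of the second kind. Writing $\partial$ for $\partial_{u_P}$ on $P$, we have proved
\[\int\partial\chi\,d\mu=2\int\chi\,d\mu' .\]
Take the product of $\mu$ and of $\mu'$ with the top dimensional volume on the other factors of $\prod\cS_i$. The formula then holds on the product, and $\mu,\mu',\partial$ are $\Gamma$-invariant. By Lemma \ref{skeleton} we can choose $\chi\geq0$ with $\sum_\gamma\chi\circ\gamma=1$. Then
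\[\int\partial\chi\,d\mu=\sum_\gamma\int(\chi\circ\gamma)\,\partial\chi\,d\mu=\int\chi\cdot\partial\Big(\sum_\gamma\chi\circ\gamma^{-1}\Big)d\mu=0 .\]
By de Bruijn--Erd\H{o}s, $\mu'\geq0$. Since $\mu'$ is invariant and $\int\chi\,d\mu'=0$, we get $\mu'=0$. So $b_Q=v_Q$ for every $Q$.
\end{proof}

\begin{lemma}\label{truncate}
Let $h_0,\dots,h_n\in\cH$ be a basis, and let $h=\sum c_jh_j\in\cH$ with $c_0c_1\neq0$. Then $h'=c_0h_0+c_1h_1$ lies in $\cH$. Consequently, if two distinct coplanar lines are spanned by points of $\cH$, then their intersection lies in $\cH$.
\end{lemma}

\begin{proof}
Put $B=\langle h_0,h_1\rangle$ and $A=\langle h_2,\dots,h_n\rangle$, and suppose $h'\notin\cH$. Take a coordinate on $\PP(B)$ with $h'=\infty$. The smallest disc containing the compact set $\cH\cap\PP(B)$ defines a norm on $B$. For this norm the reduction of $\cH\cap\PP(B)$ has at least two points and does not contain the reduction $\bar h'$. We replace $h_0,h_1$ by an orthonormal basis of $B$ in $\cH$.

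For $t\in\mathbb{R}$ let $\xi_t$ be the point of the apartment with coordinates $(0,0,a_2+t,\dots,a_n+t)$. For general $a_j$ this line meets no cell of codimension $\geq3$. Let $R_t$ be the set of points of $M_{\xi_t}$ in the reduction $\PP(\bar B)$, a line which does not depend on $t$.

For $t\gg0$ the element $h$ reduces to $\bar h'$, so $\bar h'\in R_t$. For $t\ll0$ we have $\bar h'\notin R_t$. Otherwise there would be elements $b_t+a_t\in\cH$, with $b_t\in B$ a unit vector reducing to $\bar h'$ and with $a_t\in A$ tending to $0$. By compactness, some element of $\cH\cap\PP(B)$ would then reduce to $\bar h'$.

We obtain a contradiction by showing that $R_t$ is locally constant. By (S2), a small decrease of $t$ does not change $R_t$. A small increase replaces $R_t$ by the set of projections, from the centre $\bar A$, of the points $x\in M_{\xi_t}$ outside $\bar A$. The component containing $x$ is spanned by at most three of the $\bar h_j$. So the projection of $x$ is $\bar h_0$, $\bar h_1$ or $x$, unless this component is a plane spanned by $\bar h_0,\bar h_1,\bar h_j$. In that case the projection is the intersection of the lines $\bar h_0\bar h_1$ and $x\bar h_j$. It lies in $R_t$ by Lemma \ref{planes}.
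\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{field}} for $n\geq2$]
What remains is von Staudt's construction of coordinates. Fix a basis in $\cH$ and put $F_{ij}=\{c\in K:h_i-ch_j\in\cH\}$. Inversion exchanges the non zero elements of $F_{ij}$ and $F_{ji}$. Intersecting coplanar lines gives $F_{ij}F_{jk}\subset F_{ik}$ for distinct $i,j,k$. The graph whose edges are the pairs with $F_{ij}\neq\{0\}$ is connected. Otherwise Lemma \ref{truncate} would put $\cH$ in a finite union of proper subspaces, whereas $\cH$ is Zariski dense. So we can scale the basis such that $1\in F_{ij}$ for all $i\neq j$. Then all $F_{ij}$ equal one set $F$, and $F\setminus\{0\}$ is a multiplicative group.

A point of $\PP^n(K)$ with coordinates in $F$, at least three of them non zero, is the intersection of two lines. Each of these joins a basis vector to such a point with fewer non zero coordinates. By induction all these points lie in $\cH$. Conversely, by Lemma \ref{truncate} every point of $\cH$ is of this form. The same lemma, applied to $h_0-h_1-h_2$, gives $-1\in F$, so signs are immaterial. (That this vector lies in $\cH$ follows directly, by intersecting the lines $\langle h_0-h_1,h_2\rangle$ and $\langle h_0-h_2,h_1\rangle$.) The line through $h_0-ah_1-bh_2$ and $h_1-h_2$ contains $h_0-(a+b)h_1$. So $F$ is a field and $\cH=\PP^n(F)$. As $\cH$ is compact and infinite, $F$ is a local subfield. The stabilizer of $\PP^n(F)$ is $\PGL_{n+1}(F)$.
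\end{proof}

\subsection{\rm The case $n=1$}

\begin{proof}[Proof of Theorem {\rm\ref{field}} for $n=1$]
Here $\cS$ is a locally finite tree with set of ends $\cH$. The group $\cG$ is Zariski dense and closed. Its action on triples in $\cH$ shows that it is locally compact and totally disconnected. It acts properly, as a topological group, and cocompactly on $\cS$. If $\cG$ is discrete, this gives (b). Suppose it is not. Choose a coordinate such that $\cG$ contains a hyperbolic element $\gamma:z\mapsto qz$, with $|q|<1$.

By \cite{Wi}, Lemma 1, $\cG$ has a compact open subgroup $V=V_+V_-$, where $V_\pm=\bigcap_{k\geq0}\gamma^{\pm k}V\gamma^{\mp k}$. An element of $V_\pm$ is triangular, and its diagonal part is a limit of its conjugates. So every element of $V$ is a product (lower unipotent)(diagonal)(upper unipotent) with all three factors in $\cG$. Let $B,B'\subset K$ be the groups of off-diagonal entries of the upper and the lower unipotent matrices in $\cG$. Neither is zero. Otherwise $V$ would fix a point of $\PP^1$, and an intersection of three conjugates of $V$ would be trivial.

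Put $F=\{a\in K:aB\subset B\}$. This is a closed, locally compact subring containing $q^{\pm1}$, and its bounded closed subsets are compact. Hence each $a\neq0$ has a power in $q^{\mathbb{Z}}\cdot\{u\in F:|u|=1\}$. The last set is a compact semigroup in $K^*$, hence a group. So $F$ is a local subfield. For small $b\in B$ and $c\in B'$, the identity
\[\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}=
\begin{pmatrix}1&0\\c/e&1\end{pmatrix}\begin{pmatrix}e&0\\0&1/e\end{pmatrix}\begin{pmatrix}1&b/e\\0&1\end{pmatrix},\quad e=1+bc,\]
shows that $e^2\in F$ and $b/e\in B$. If the characteristic is not $2$, then $e\in F$ because $e$ is near $1$. In characteristic $2$ we get $Bc\subset F^{1/2}$, which has dimension two over $F$. Equality would contradict the definition of $F$. So $\dim_FB=1$, and $b/e\in B$ again gives $e\in F$. In both cases $BB'=F$. The same argument applies with $B$ and $B'$ exchanged, so both are lines over $F$. After scaling the coordinate, $B=B'=F$. Then ${\rm PSL}_2(F)\subset\cG$ and $V\subset\PGL_2(F)$.

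Let $g\in\cG$. Take a translation $u\neq1$ which is the commutator of two very small elements of ${\rm PSL}_2(F)$. Then $gug^{-1}\in[V,V]\subset{\rm PSL}_2(F)$. This element is unipotent, so its fixed point $g\infty$ is $F$-rational. Thus $\PP^1(F)\subset\cH$ is $\cG$-stable. Since $\cG$ acts cocompactly on $\cS$, it follows that $\cH=\PP^1(F)$.
\end{proof}

\begin{remarks}\label{comp1} {\it Comparison with} \cite{K-L,Q}.
Kleiner and Leeb, and Quint, prove that in higher rank a Zariski dense convex cocompact group is built from lattices and groups of rank one. Quint's result includes $p$-adic groups. Theorem \ref{field} is of the same nature. However, the ground field here is not locally compact, and the skeleton is not assumed to be convex in the building. Its convexity is in effect what Lemma \ref{planes} proves. The averaging in that lemma is a form of the mass transport principle. The link between the de Bruijn--Erd\H{o}s theorem and the equality $c_1^2=3c_2$ for line arrangements is in \cite{E-F-U}.
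\end{remarks}

\section{\rm The classification}

\subsection{\rm Arbitrary $Y$}

\begin{theorem}\label{main}
Let $(Y,\Omega,\Gamma)$ be an algebraic uniformization such that the Zariski closure $G$ of $\Gamma$ is connected. There are a surjective homomorphism $G\rightarrow\prod_{i=1}^s\PGL_{n_i+1}$, with $s\geq0$, and an equivariant rational map $\phi:Y\dashrightarrow\prod\PP^{n_i}$ with the following properties.
\begin{enumerate}
\item[\rm (1)] $\phi$ is regular on $\Omega$ and maps it onto a product $D=\prod\Omega_i$. Each $\Omega_i$ is a Drinfeld space $\Omega^{n_i}_{F_i}$, or $n_i=1$ and $\Omega_i$ is the set of ordinary points of a Schottky group.
\item[\rm (2)] The image $\bar\Gamma$ of $\Gamma$ is a cocompact lattice in $\prod\cG_i$. Here the stabilizer $\cG_i$ of $\Omega_i$ is $\PGL_{n_i+1}(F_i)$ or contains a Schottky group with finite index.
\item[\rm (3)] The kernel of $\Gamma\rightarrow\bar\Gamma$ contains, with finite index, a central subgroup $\mathbb{Z}^r$ of $\Gamma$.
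\item[\rm (4)] If ${\rm Aut}(X)$ is countable, for instance if $X$ is smooth and of general type, then $r=0$. If $r=0$, then $\phi$ is a morphism on $Y$ and $\Omega=\phi^{-1}(D)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)--(3) follow from Proposition \ref{reduction}, Theorems \ref{product} and \ref{field}, and Lemma \ref{skeleton}.

If $r>0$, then the connected centre of $G$ has positive dimension. It preserves $\Omega$ by Lemmas \ref{divisors}(2) and \ref{stable}, and so it acts on $X$. An element acting trivially on $X$ lies in the countable group $\Gamma$, by Baire's theorem. Hence ${\rm Aut}(X)$ is uncountable.

If $r=0$, then $\Omega\rightarrow D$ is a proper map. Let $Y'$ be the closure of the graph of $\phi$. Then $\Omega$ is closed and dense in the preimage of $D$ in $Y'$, hence equal to it. So the locus where $Y'\rightarrow Y$ is an isomorphism contains a fibre of $Y'\rightarrow\prod\PP^{n_i}$. This locus is $G$-stable and $G$ is transitive on $\prod\PP^{n_i}$. Therefore $Y'=Y$.
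\end{proof}

\begin{corollary}
If $G$ is simple, then it is of type $A_n$. If moreover $n\geq2$, then $\Gamma$ is, modulo a finite subgroup, an arithmetic cocompact lattice in $\PGL_{n+1}(F)$ for a local subfield $F\subset K$.
\end{corollary}

\begin{proof}
The centre of $\Gamma$ is finite, so $r=0$ and $s=1$. For $n\geq2$, the lattices in $\PGL_{n+1}(F)$ are arithmetic by the theorems of Margulis and Venkataramana \cite{Ma,Ve}.
\end{proof}

The groups $\bar\Gamma$ of the theorem do have algebraic quotients. For one factor this is due to Mumford, Mustafin and Kurihara. We include a short proof, since we need the statement for products.

\begin{lemma}\label{ample}
Suppose that $\bar\Gamma$ acts freely on $D$. Let $\kappa_i$ be the line bundle on $\bar X=D/\bar\Gamma$ induced by the canonical bundle of $\Omega_i$. Then $\bar X$ is projective and $\kappa=\sum\kappa_i$ is ample. If $s\geq2$, then $\kappa_1$ is not ample.
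\end{lemma}

\begin{proof}
Choose $2(n_i+1)$ elements $h_{ij}\in\cH_i$ in general position. Let $g\in{\rm SL}(W_i)$. Among the numbers $\|gh_{ij}\|$, the $n_i+1$ smallest have product $\geq c$, and the largest of these is $\geq c\|g\|$, with $c>0$ independent of $g$. Hence $\prod_j\|gh_{ij}\|\geq c'\|g\|^{n_i+1}$. Let $\omega$ be the bicanonical form on $\prod\PP^{n_i}$ with simple poles along the $h_{ij}$. By Lemma \ref{proper}, the forms $\gamma^*\omega$, $\gamma\in\bar\Gamma$, tend to zero uniformly on compact subsets of $D$. So the coefficients of
\[\prod_{\gamma\in\bar\Gamma}(1-\gamma^*\omega\cdot t)=1+\sum_{k\geq1}\theta_kt^k\]
are sections of $2k\kappa$ without a common zero. Thus a multiple of $\kappa$ defines a morphism $\bar X\rightarrow\PP^M$.

On a finite cover of an irreducible component of a fibre, $\kappa$ is trivial and all $\theta_k$ are constant. On its preimage in $D$ the ratios $\gamma^*\omega/\omega$ therefore take countably many values, and so are locally constant. The polar divisors of the $\gamma^*\omega$ span an ample linear system which is stable under $\prod\PGL_{n_i+1}$. It has no base points, so the ratios define a finite map. Hence the component is a point. The morphism $\bar X\rightarrow\PP^M$ is therefore finite, which proves the first statement.

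A section of $m\kappa_1$ restricts to an analytic function on each slice $\{z\}\times\Omega_2\times\cdots\times\Omega_s$. This function is bounded. Indeed, by Lemma \ref{proper} the elements of $\bar\Gamma$ moving a point of the slice into a given compact set have bounded first component. A bounded analytic function on $\PP^1$ minus a compact set of $K$-points is constant (see \cite{G-P}). Restricting to lines, we see that the section is constant on the slices. So $\kappa_1$ is not ample if $s\geq2$.
\end{proof}

\subsection{\rm The case $Y=\PP^n$}

\begin{theorem}\label{Pn}
Let $(\PP^n,\Omega,\Gamma)$ be an algebraic uniformization. In suitable coordinates one of the following holds.
\begin{enumerate}
\item[\rm (i)] $\Omega=\PP^n$ and $\Gamma$ is finite.
\item[\rm (ii)] $\Omega=\mathbb{G}_m^n$ and $\Gamma$ contains a lattice of this torus with finite index.
\item[\rm (iii)] $n=1$, and $\Omega$ is the set of ordinary points of a Schottky group of finite index in $\Gamma$.
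\item[\rm (iv)] $n\geq2$, $\Omega=\Omega_F^n$ for a local subfield $F\subset K$, and $\Gamma$ is a cocompact lattice in $\PGL_{n+1}(F)$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to identify $\Omega$. Finitely generated linear groups are residually finite, and there are finitely many conjugacy classes of elements with fixed points. So we may assume that $G$ is connected, that $\Gamma$ acts freely on $\Omega$, and that $\bar\Gamma$ acts freely on $D$. Write $\PP^n=\PP(V)$ and $d=\dim D$.

We will use that a line bundle defined by a character of a freely acting group is numerically trivial. Indeed, on a smooth projective curve it comes from a character of the topological fundamental group. This group is free, so the character is an $m$th power for all $m$.

{\it Step} 1. Suppose that $\cL$ contains no hypersurface. Then the generic line lies in $\Omega$. By Proposition \ref{cont} every line meeting $\Omega$ lies in $\Omega$, and we have (i). From now on $\cL$ contains a hypersurface $\{f=0\}$. By Lemma \ref{unipotent} the closure of the $G_2$-orbit of a point of $\Omega(K)$ lies in $\Omega$. It misses the hypersurface, so it is a point. Hence $G_2=1$ and $G_1$ is a central torus.

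Let $V=\bigoplus V_j$ be the decomposition into weight spaces for $G_1$. Let $T_1\subset\PGL(V)$ be the torus of the transformations that are scalar on each $V_j$. It commutes with $G$. By Lemmas \ref{divisors}(2) and \ref{stable} it preserves $\Omega$ and each fibre of $\phi$.

{\it Step} 2. {\it Each irreducible component $S$ of a fibre of $\Omega\rightarrow D$ is a $T_1$-orbit.} The quotient $S/(\Gamma\cap G_1)$ is finite over $X$, so it is a complete variety. For $\ell\in V_j^*$, the function $\ell^{\deg f}/f$ is a section of a numerically trivial line bundle on it. So $\ell$ vanishes nowhere or everywhere on $S$. Hence the $V_j$-components of any two points of $S$ span the same subspace, which is the claim. In particular $\dim T_1\geq n-d$. If $s=0$, then $\Omega$ is an open $T_1$-orbit and we have (ii).

{\it Step} 3. Let $s\geq1$. The group $GT_1$ is reductive, with connected centre $T_1$ and of rank $d+\dim T_1\geq n$. So it is the Levi subgroup $(\prod{\rm GL}(V_j))/\mathbb{G}_m$. Thus exactly $s$ of the $V_j$ have dimension $\geq2$.

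The $i$th component of $\phi$ is given by forms of some degree $e_i>0$ without a common factor. They have no common zero on $\Omega$. So on $X$ the line bundles $(n+1)\phi^*\kappa_i$ and $e_i(n_i+1)K_X$ differ by a character of $\Gamma$. Since $X\rightarrow\bar X$ is surjective, the $\kappa_i$ are numerically positive multiples of each other. Lemma \ref{ample} forces $s=1$.

A summand $V_j$ of dimension one would give a $G$-stable hyperplane, and hence a non zero section of a line bundle numerically equivalent to $-K_X$. This is impossible, as $K_X$ is positive on every curve which is not contracted in $\bar X$. Therefore $V=V_1$, $G=\PGL(V)$ and $d=n$.

{\it Step} 4. Now $\phi$ is a surjective equivariant morphism $\PP^n\rightarrow\PP^n$. The preimage of a hyperplane from $\cH_1$ lies in $\cL$. It is stable under a Borel subgroup of $G$, so its support is a hyperplane. Let $\cH$ be the closure of the $\Gamma$-orbit of this hyperplane. By Lemmas \ref{divisors}, \ref{proper} and \ref{bounded}(2) we have $\Omega=\Omega(\cH)$. Theorem \ref{field} gives (iii) or (iv).
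\end{proof}

\begin{remarks}\label{comp2}
(1). Algebraicity cannot be omitted, as the Hopf surfaces $(\mathbb{A}^2\setminus\{0\})/\mathbb{Z}$ show. Linearity of the action is used in Proposition \ref{limit}. We say nothing about groups of non linear automorphisms.\\
(2). {\it Comparison with} \cite{Mus,Ku,P-V,Vo}. These papers start from a group acting on a building and construct a domain. In \cite{P-V,Vo} the group is a lattice over a given local field, and the domain is a set of stable points in a flag variety. Here the group and the domain are arbitrary, and the local field is part of the conclusion.\\
(3). {\it The archimedean case}. Complex projective manifolds with a flat projective structure are classified in \cite{J-R}, where the ball is detected by its K\"ahler--Einstein metric. Quotients of non classical flag domains are not algebraic by \cite{G-R-T}, and cocompact domains in real flag manifolds are studied in \cite{Zi}.\\
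(4). {\it The methods}. The Laurent series argument in Proposition \ref{cont} is that of Levi's extension theorem, whose rigid analytic version is due to Bartenwerfer \cite{Ba}. Producing a continuous group from a cocompact discrete one by rescaling, as in Lemma \ref{torus}, is an idea familiar from the work of Benz\'ecri and Frankel on convex domains (see \cite{Fr}). The description of automorphisms of toric varieties used in \S 4 goes back to Demazure and Cox \cite{De,Co}.
\end{remarks}

\section{\rm Automorphisms of the uniformized varieties}

Let $J(m)$ be Jordan's constant: a finite subgroup of ${\rm GL}_m$ of order prime to the characteristic has an abelian subgroup of index at most $J(m)$. By \cite{V-P}, no linear bound of the following kind holds for $n=1$.

\begin{corollary}
Let $K$ have characteristic $p>0$, and let $n\geq2$ with $p\nmid n+1$. Let $(\PP^n,\Omega,\Gamma)$ be an algebraic uniformization such that $\Gamma$ acts freely and $X$ is of general type. Then $|{\rm Aut}(X)|\leq J(n+1)\cdot K_X^n$.
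\end{corollary}

\begin{proof}
By Theorem \ref{Pn}, $\Omega=\Omega_F^n$. Let $\mathbb{F}_q$ be the residue field of $F$, and let $\nu$ be the number of $\Gamma$-orbits of vertices in the building of $\PGL_{n+1}(F)$. Kurihara's computation of the Chern numbers \cite{Ku} gives
\[K_X^n=(n+1)^{n-1}\,\nu\prod_{i=1}^n(q^i-1)\ \geq\ \nu\,\frac{q^{n+1}-1}{q-1}.\]
The space $\Omega_F^n$ is simply connected, and its automorphism group is $\PGL_{n+1}(F)$ by \cite{Be2}. So the finite group ${\rm Aut}(X)$ is $\Gamma'/\Gamma$ for a cocompact lattice $\Gamma'$. For a vertex $v$ we get $|{\rm Aut}(X)|\leq\nu\,|\Gamma'_v|$.

Since $p\nmid n+1$, an element of order $p$ of $\PGL_{n+1}(F)$ lifts to a unipotent matrix over $F$. Its conjugates accumulate at $1$, so it does not lie in a cocompact lattice. Hence $\Gamma'_v$ has order prime to $p$ and embeds in $\PGL_{n+1}(\mathbb{F}_q)$. An abelian subgroup of ${\rm GL}_{n+1}(\mathbb{F}_q)$ of order prime to $p$ spans an algebra of dimension at most $n+1$, so its order is at most $q^{n+1}-1$. Therefore $|\Gamma'_v|\leq J(n+1)(q^{n+1}-1)/(q-1)$.
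\end{proof}

\begin{small}
\begin{thebibliography}{XXXX}
\bibitem[B-P-R]{B-P-R} M.~Baker, S.~Payne, J.~Rabinoff, {\it On the structure of non-archimedean analytic curves}, Contemp. Math. 605 (2013).
\bibitem[Ba]{Ba} W.~Bartenwerfer, {\it Der allgemeine Kontinuit\"atssatz f\"ur $k$-meromorphe Funktionen im Dizylinder}, Math. Ann. 191 (1971).
\bibitem[Be1]{Be1} V.~G.~Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[Be2]{Be2} V.~G.~Berkovich, {\it The automorphism group of the Drinfeld half-plane}, C. R. Acad. Sci. Paris 321 (1995).
\bibitem[Br]{Br} M.~Brion, {\it Linearization of algebraic group actions}, Handbook of group actions IV, 2018.
\bibitem[B-E]{B-E} N.~G.~de Bruijn, P.~Erd\H{o}s, {\it On a combinatorial problem}, Indag. Math. 10 (1948).
\bibitem[Co]{Co} D.~Cox, {\it The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995).
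\bibitem[De]{De} M.~Demazure, {\it Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ec. Norm. Sup. 3 (1970).
\bibitem[E-F-U]{E-F-U} S.~Eterovi\'c, F.~Figueroa, G.~Urz\'ua, {\it On the geography of line arrangements}, Adv. Geom. 22 (2022).
\bibitem[F-S]{F-S} E.~M.~Feichtner, B.~Sturmfels, {\it Matroid polytopes, nested sets and Bergman fans}, Port. Math. 62 (2005).
\bibitem[Fr]{Fr} S.~Frankel, {\it Complex geometry of convex domains that cover varieties}, Acta Math. 163 (1989).
\bibitem[G-P]{G-P} L.~Gerritzen, M.~van der Put, {\it Schottky groups and Mumford curves}, Lecture Notes in Math. 817, 1980.
\bibitem[G-R-T]{G-R-T} P.~Griffiths, C.~Robles, D.~Toledo, {\it Quotients of non-classical flag domains are not algebraic}, Algebr. Geom. 1 (2014).
\bibitem[J-R]{J-R} P.~Jahnke, I.~Radloff, {\it Projective uniformization, extremal Chern classes and quaternionic Shimura curves}, Math. Ann. 363 (2015).
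\bibitem[dJ]{dJ} A.~J.~de Jong, {\it Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[J-S-Y]{J-S-Y} M.~Joswig, B.~Sturmfels, J.~Yu, {\it Affine buildings and tropical convexity}, Albanian J. Math. 1 (2007).
\bibitem[K-L]{K-L} B.~Kleiner, B.~Leeb, {\it Rigidity of invariant convex sets in symmetric spaces}, Invent. Math. 163 (2006).
\bibitem[Ku]{Ku} A.~Kurihara, {\it Construction of $p$-adic unit balls and the Hirzebruch proportionality}, Amer. J. Math. 102 (1980).
\bibitem[Ma]{Ma} G.~A.~Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Mu1]{Mu1} D.~Mumford, {\it An analytic construction of degenerating curves over complete local rings}, Compositio Math. 24 (1972).
\bibitem[Mu2]{Mu2} D.~Mumford, {\it An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. 101 (1979).
\bibitem[Mus]{Mus} G.~A.~Mustafin, {\it Nonarchimedean uniformization}, Math. USSR Sbornik 34 (1978).
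\bibitem[P-V]{P-V} M.~van der Put, H.~H.~Voskuil, {\it Symmetric spaces associated to split algebraic groups over a local field}, J. Reine Angew. Math. 433 (1992).
\bibitem[Q]{Q} J.-F.~Quint, {\it Groupes convexes cocompacts en rang sup\'erieur}, Geom. Dedicata 113 (2005).
\bibitem[Sp]{Sp} D.~Speyer, {\it Tropical linear spaces}, SIAM J. Discrete Math. 22 (2008).
\bibitem[Ve]{Ve} T.~N.~Venkataramana, {\it On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988).
\bibitem[Vo]{Vo} H.~H.~Voskuil, {\it Non-archimedean flag domains and semistability I}, arXiv:math/0011274.
\bibitem[V-P]{V-P} H.~H.~Voskuil, M.~van der Put, {\it Mumford curves and Mumford groups in positive characteristic}, arXiv preprint, July 2017.
\bibitem[Wi]{Wi} G.~Willis, {\it The structure of totally disconnected, locally compact groups}, Math. Ann. 300 (1994).
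\bibitem[Zi]{Zi} A.~Zimmer, {\it Proper quasi-homogeneous domains in flag manifolds and geometric structures}, arXiv:1507.06921.
\end{thebibliography}
\end{small}
\end{document}
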